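\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\widetilde O}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\MSF}{\mathrm{MSF}}
\newcommand{\Apply}{\texttt{Apply}}
\newcommand{\Settle}{\texttt{Settle}}
\newcommand{\Pop}{\texttt{Pop}}
\newcommand{\calS}{\mathcal S}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\quad}

\title{\Large Fully Dynamic Min-Cut of Polylogarithmic Size in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

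\begin{abstract}
For every $c$, we give a deterministic fully dynamic algorithm that maintains an exact minimum cut, whenever its size is at most $c$, in $c^7n^{o(1)}$ worst-case time per update. With either amortization or randomization, the update time becomes $\poly(c,\log n)$. Subpolynomial update time was previously known for $c=(\log n)^{o(1)}$ in the worst case [Jin, Sun, and Thorup, SODA'24] and for $c=2^{\log^{3/4-\Omega(1)}n}$ with amortization [El-Hayek, Henzinger, and Li, SODA'26]. Polylogarithmic update time was known only for $c\le1$.
\end{abstract}

\section{Introduction}

A fully dynamic graph algorithm keeps the solution to a problem up to date while edges are inserted and deleted one at a time. Its update time is \emph{worst-case} if the bound applies to each update separately, and \emph{amortized} if it applies to the average over a sequence. A randomized algorithm may face an \emph{oblivious} adversary, who fixes the updates in advance, or an \emph{adaptive} one, who sees the earlier outputs.

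We consider the fully dynamic minimum $c$-cut problem. Let $\lambda$ denote the edge connectivity of the current $n$-vertex graph. After each update, the algorithm must list the edges of a minimum cut if $\lambda\le c$, and otherwise report that $\lambda>c$. We write $\tO(\cdot)$ to hide factors polylogarithmic in $n$.

The cases $c=0$ and $c=1$ are connectivity and $2$-edge connectivity. Frederickson's data structures~\cite{Fre85,Fre97}, combined with sparsification~\cite{EGIN97}, solve both in $O(\sqrt n)$ worst-case time. Polylogarithmic amortized bounds followed, first with randomization~\cite{HK99} and then deterministically~\cite{HDT01}. Randomized polylogarithmic worst-case bounds were obtained for connectivity in~\cite{KKM13,MP26}. Meierhans, Probst Gutenberg, and Yeh~\cite{MPY26} very recently extended them to $2$-edge connectivity and minimum spanning forests.

For larger $c$ there are two lines of work. The first is based on tree packing. Thorup~\cite{Tho07} achieved $\tO(c^{14.5}\sqrt n)$ worst-case time, which de Vos and Christiansen~\cite{dVC25} lowered to $\tO(c^{5.5}\sqrt n)$. The second is based on expander hierarchies. Building on the pairwise edge connectivity algorithm of Jin and Sun~\cite{JS21}, Jin, Sun, and Thorup~\cite{JST24} achieved deterministic $n^{o(1)}$ worst-case time for $c=(\log n)^{o(1)}$. El-Hayek, Henzinger, and Li~\cite{EHL26} widened the range to $c=2^{O(\log^{3/4-\delta}n)}$ for any constant $\delta>0$, with deterministic $n^{o(1)}$ amortized time. They explain that their method does not give $\poly(c)\,n^{o(1)}$ time for all $c$, because each level of the hierarchy multiplies the number of updates by a factor that depends on $c$.

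With no bound on $\lambda$, Goranci et al.~\cite{GHN23} maintain the edge connectivity of a simple graph in randomized $\tO(n)$ worst-case time. The best bound is now $\tO(n^{12/13})$, due to Kenneth-Mordoch and Krauthgamer~\cite{KK26}. If approximation is allowed, a factor of $\sqrt{2+o(1)}$ can be maintained in polylogarithmic amortized time~\cite{TK00}. For a factor of $1+o(1)$, the known bounds are $\tO(\sqrt n)$ worst-case~\cite{Tho07} and $n^{o(1)}$ amortized~\cite{EHL25,EHL26}.

These results leave two questions. Can every subpolynomial cut size be handled in subpolynomial time? Is polylogarithmic time possible for any $c\ge2$? We answer both positively by reducing the problem to dynamic minimum spanning forests, with overhead $\poly(c,\log n)$.

\begin{theorem}\label{thm:main}
For every positive integer $c$, the fully dynamic minimum $c$-cut problem on an undirected multigraph with $n$ vertices and $n^{O(1)}$ edges can be solved with each of the following update times:
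\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $c^7n^{o(1)}$ worst-case, deterministically, where the $n^{o(1)}$ factor does not depend on $c$;
\item $\tO(c^7)$ amortized, deterministically;
\item $\tO(c^7)$ worst-case, with high probability against an adaptive adversary;
\item $\tO(c^5)$ worst-case, with high probability against an oblivious adversary.
\end{enumerate}
\end{theorem}

Part (a) extends the theorem of~\cite{JST24} to every $c=n^{o(1)}$. This range contains that of~\cite{EHL26}, and no amortization is needed. To our knowledge, parts (b)--(d) are the first polylogarithmic bounds even for testing $3$-edge connectivity. Parts (c) and (d) use the minimum spanning forest algorithm of the recent preprint~\cite{MPY26}; parts (a) and (b) do not depend on it.

The theorem has two consequences for graphs of arbitrary edge connectivity. The first uses the algorithm of~\cite{KK26} for large minimum degree, and the second uses edge sampling.

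\begin{corollary}\label{cor:exact}
The exact edge connectivity of a simple graph can be maintained in $\tO(n^{5/6})$ worst-case time per update, with high probability against an oblivious adversary.
\end{corollary}

\begin{corollary}\label{cor:approx}
For $0<\varepsilon<1$, the edge connectivity of a multigraph with $n^{O(1)}$ edges can be maintained within a factor $1\pm\varepsilon$ in $\tO(\varepsilon^{-10})$ worst-case time per update, with high probability against an oblivious adversary.
\end{corollary}

\subsection{Techniques}

We follow the tree packing approach. Our main contribution is a data structure that removes its $\sqrt n$ factor.

\subsubsection{From Minimum Cuts to Minimum Covers}

Let $T$ be a tree on the vertex set of the graph, and view the graph edges as \emph{chords} of $T$. A chord \emph{covers} the tree edges on the path between its endpoints. The chords covering a tree edge $g$ are exactly the edges of the cut defined by $T-g$. By the work of Thorup~\cite{Tho07} and de Vos and Christiansen~\cite{dVC25}, it essentially suffices to maintain a least covered edge in each of $\tO(c^3)$ trees.

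This is easy when the tree is fixed, since inserting a chord just adds one along a path. However, the trees of a packing change by edge swaps that we do not control. A single swap reroutes every chord that covered the removed edge.

\subsubsection{Localizing the Chords}

Put $h=c+1$. We partition $T$ into connected clusters, each with at most two boundary nodes and $\tO(h)$ chord endpoints. The path between the boundary nodes of a cluster is its \emph{spine}. For a chord joining two clusters, we record only its \emph{trace}: the two paths that lead from its endpoints to the spines of their clusters. Changes to $T$ outside these two clusters leave the trace intact.

The trace omits the middle of the chord's path. To compensate, we set aside a \emph{certificate}, initially consisting of at most half of the chords. Whenever a chord outside the certificate covers an edge that is not in its trace, at least $h$ certificate chords cover that edge too (Lemma~\ref{lem:cert}). The omission therefore affects only cuts that are too large to matter. We then treat the certificate chords in the same way on a new level.

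For a cut that splits no cluster, $h$ successive spanning forests of the graph of clusters would be a certificate~\cite{NI92}. The main difficulty is that the cut may split one cluster, at an unknown place on its spine. We handle all such splits at once by weighting each chord with the position at which it attaches to a spine, and taking \emph{minimum} spanning forests for both directions of the spine.

\subsubsection{The Fully Dynamic Algorithm}

An update destroys $O(1)$ clusters on each level, so each level gives up $\tO(h)$ chords. We do not pass these chords to the next level. They skip all existing levels and are placed in new levels on top. This is safe because a level only needs its certificate chords to be handled somewhere above it. As a result, the costs of the levels add up instead of multiplying, and we can afford polylogarithmically many levels.

Several ingredients have earlier sources. Clusters with two boundary nodes come from Frederickson's work and from top trees~\cite{Fre97,AHLT05}. Avoiding an unknown vertex by means of a small family of subgraphs is a common device in fault-tolerant constructions, for example~\cite{DK11}. Alternating between contraction and sparsification is central to~\cite{MP26,MPY26}, and the expander-based $2$-edge connectivity algorithm of~\cite{MPY26} also defers the covering information of some edges to later levels. Our rebuilding schedules adapt the logarithmic method~\cite{BS80}, as used for spanning forests in~\cite{HDT01}, and the batching scheme of~\cite{NSW17}.

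\section{Preliminaries}\label{sec:prelim}

\head{Notation}
The input $G=(V,E)$ is a loopless unweighted multigraph on $n\ge2$ vertices. An update inserts or deletes one edge. We are given a bound $m$ on the number of edges present at any time, with $n\le m\le n^{O(1)}$, and we may assume $c\le m$. For $X\subseteq V$, let $\partial X$ be the set of edges with exactly one endpoint in $X$. Thus $\lambda=\min_{\emptyset\ne X\subsetneq V}|\partial X|$. We use a RAM with $\Theta(\log n)$-bit words. High probability statements concern update sequences of polynomial length.

\head{Minimum Spanning Forests}
Ties between edge weights are broken by fixed edge identifiers, so each weighted graph $H$ has a unique minimum spanning forest $\MSF(H)$. An edge lies outside $\MSF(H)$ if and only if lighter edges connect its endpoints. In that case it is the heaviest edge of the cycle it forms with $\MSF(H)$. One update of $H$ adds at most one edge to the forest and removes at most one.

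\begin{theorem}\label{thm:msf}
The minimum spanning forest of a weighted $N$-vertex graph can be maintained under edge insertions and deletions with each of the following update times:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $N^{o(1)}$ worst-case, deterministically~\cite{NSW17,CGL20};
\item $O(\log^4N)$ amortized, deterministically, starting with no edges~\cite{HDT01};
\item $\poly(\log N)$ worst-case, with high probability at each update~\cite[Theorem 1.1]{MPY26}.
\end{enumerate}
\end{theorem}

Fix one of these algorithms, and let $\tau$ be its update time on the graphs of size $n^{O(1)}$ that we give it. Parallel edges are handled by subdividing each edge and making one half lighter than all original edges. When a data structure needs many small graphs, it stores their disjoint union in one instance with a preallocated pool of vertices. Hence creating or discarding a graph costs $O(\tau)$ per vertex and edge, and failure probabilities are polynomially small in $n$.

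\head{Dynamic Trees}
We use the following standard operations on a forest subject to links and cuts. Each takes $\tO(1)$ deterministic worst-case time. Top trees~\cite{AHLT05} let us add a number to all edge values on a path, find an edge of least value in a tree, and compute distances and the median of three nodes. Medians give lowest common ancestors. Euler tour trees~\cite{HK99} give the total vertex weight of a tree and list its vertices of positive weight one at a time. In a rooted tree of bounded degree, they also let us compare nodes in preorder, assign a label to all nodes of a subtree, and read the label of a node. A node keeps its label under links and cuts. We use $O(\log^2n)$ independent label fields.

\section{Review: Greedy Tree Packing}\label{sec:packing}

Tree packings underlie the minimum cut algorithms of~\cite{Kar00,TK00,Tho07}; see~\cite{AK25} for recent bounds. We use the version of de Vos and Christiansen~\cite{dVC25}. They show that with $\tO(\lambda^3)$ greedy trees, some minimum cut is either crossed just once by a tree or is the boundary of a component of lightly loaded edges. They also bound the number of changes to such a packing per update by $\tO(\lambda^5)$. We give direct proofs of both facts, because Theorem~\ref{thm:main}(d) needs \emph{many} trees in the first alternative.

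For a positive integer $\mu$, which serves as an estimate of $\lambda$, let
\[
\kappa=\lceil\ln m\rceil,\qquad k=1600\mu^3\kappa,\qquad \Delta=160\mu\kappa,\qquad U=2k/\mu+\Delta+1 .
\]

\begin{definition}
The \emph{$\mu$-packing} of $G$ consists of forests $F_1,\dots,F_k$. The \emph{load} $L_i(e)$ is the number of forests among $F_1,\dots,F_i$ that contain $e$. The forest $F_i$ is the minimum spanning forest, under the weights $L_{i-1}$, of the edges $e$ with $L_{i-1}(e)<U$.
\end{definition}

\subsection{Minimum Cuts in the Packing}

Call $X\subseteq V$ \emph{$\sigma$-strong} if every partition of $X$ into $p$ nonempty parts has at least $\sigma(p-1)$ edges of $G[X]$ between different parts. The set $V$ is $(\lambda/2)$-strong, since for $p\ge2$ at least $\lambda$ edges leave each part.

\begin{lemma}\label{lem:load}
Suppose $\lambda\ge\mu$. Then no load reaches $U$, so each $F_i$ is the minimum spanning tree of $G$ under $L_{i-1}$. If $X$ is $\sigma$-strong with $\sigma\ge\mu/2$, then $L_i(e)\le i/\sigma+\Delta$ for all $i\le k$ and all edges $e$ of $G[X]$.
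\end{lemma}

\begin{proof}
First consider the packing defined without the restriction $L_{i-1}(e)<U$. Let $\eta=1/(40\mu)$ and $y_i(e)=(1+\eta)^{L_i(e)}$. Let $Y_i$ be the sum of $y_i$ over the edges of $G[X]$.

The edges of $F_i$ inside $X$ belong to the minimum spanning tree $F'$ of $G[X]$ under $L_{i-1}$. For $t\ge0$, let $p$ be the number of components into which the edges of $G[X]$ with $y_{i-1}\le t$ divide $X$. Then $F'$ has exactly $p-1$ edges with $y_{i-1}>t$, while $G[X]$ has at least $\sigma(p-1)$. Integrating over $t$ gives $\sum_{e\in F'}y_{i-1}(e)\le Y_{i-1}/\sigma$. Therefore $Y_i\le(1+\eta/\sigma)Y_{i-1}$, and so $Y_i\le m\exp(i\eta/\sigma)$. Since $\ln(1+\eta)\ge\eta/(1+\eta)$,
\[
L_i(e)\le(1+\eta)\Big(\frac i\sigma+\frac\kappa\eta\Big)\le\frac i\sigma+\frac{2\eta k}\mu+\frac{2\kappa}\eta=\frac i\sigma+\Delta .
\]
Taking $X=V$ shows that all loads are below $U$. The restriction thus has no effect, and the two packings coincide.
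\end{proof}

For a positive integer $s$, call an edge $e$ \emph{$s$-light} if $L_k(e)\le 2k/(s+1)+\Delta$, and \emph{$s$-heavy} otherwise.

\begin{lemma}\label{lem:dichotomy}
Suppose $\mu\le\lambda<2\mu$, and let $X$ be an inclusion-minimal set with $|\partial X|=\lambda$. At least one of the following holds.
\begin{enumerate}[itemsep=0pt]
\item For at least $k/(10\mu)$ indices $i$, the tree $F_i$ has exactly one edge in $\partial X$.
\item $G[X]$ is connected, all its edges are $\lambda$-light, and all edges of $\partial X$ are $\lambda$-heavy.
\end{enumerate}
\end{lemma}

\begin{proof}
By minimality, at least $\lambda+1$ edges leave each nonempty proper subset of $X$. A partition of $X$ into $p\ge2$ parts therefore has at least $((\lambda+1)p-\lambda)/2\ge(\lambda+1)(p-1)/2$ edges between its parts. So $X$ is $\frac{\lambda+1}2$-strong. In particular $G[X]$ is connected, and its edges are $\lambda$-light by Lemma~\ref{lem:load}.

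Assume that the first alternative fails. Every tree meets $\partial X$, and $k/(10\mu)=\mu\Delta\le\lambda\Delta$. Hence $\sum_{e\in\partial X}L_i(e)\ge2i-\lambda\Delta$ for every $i\le k$. For $e\in\partial X$ define the deficit
\[
d_i(e)=2i/\lambda+\Delta-L_i(e).
\]
The deficits are nonnegative by Lemma~\ref{lem:load}, and their sum is at most $2\lambda\Delta$. So the set $A_i=\{e\in\partial X:d_i(e)>4\Delta\}$ has at most $\lambda/2$ elements.

We show by induction that $\Psi_i=\sum_{e\in A_i}(d_i(e)-4\Delta)$ is at most $\lambda/2$. We have $\Psi_0=0$. In round $i$, each deficit rises by $2/\lambda$, and the deficits of edges in $F_i$ also fall by one. The edge $e^*$ of $\partial X$ that is lightest under $L_{i-1}$ belongs to $F_i$ and maximizes $d_{i-1}$. If $e^*\in A_i$, then
\[
\Psi_i\le\Psi_{i-1}+2|A_i|/\lambda-1\le\Psi_{i-1}.
\]
If $e^*\notin A_i$, then every $e\in\partial X$ has $d_i(e)\le d_i(e^*)+1\le4\Delta+1$, so $\Psi_i\le|A_i|\le\lambda/2$. This completes the induction.

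Every $e\in\partial X$ now satisfies $d_k(e)\le4\Delta+\lambda/2\le5\Delta$, that is, $L_k(e)\ge2k/\lambda-4\Delta$. It is $\lambda$-heavy because
\[
\frac{2k}\lambda-\frac{2k}{\lambda+1}>\frac{2k}{4\mu^2}=5\Delta. \qedhere
\]
\end{proof}

\subsection{Maintaining the Packing}

Fix a path of dummy edges through $V$, and let $T_i$ be the minimum spanning tree obtained by adding these edges, with weight $U$, to the graph that defines $F_i$. Then $T_i$ is always a tree on $V$, and its non-dummy edges form $F_i$. A \emph{swap} replaces one edge of a tree by another so that the result is a tree.

\begin{lemma}\label{lem:recourse}
The trees $T_1,\dots,T_k$ and all loads can be maintained in $\tO(\mu^5\tau)$ time per update of $G$. An update causes $\tO(\mu^2)$ swaps in each $T_i$ and changes $L_k$ on $\tO(\mu^2)$ edges.
\end{lemma}

\begin{proof}
We compare the packings of $G$ and $G'=G+e$, marking the latter with primes. This covers both insertions and deletions.

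We claim that $L_i'(f)\le L_i(f)$ for all edges $f$ of $G$. By induction on $i$, the only case to check is $L_{i-1}'(f)=L_{i-1}(f)$ and $f\in F_i'$. Then this load is below $U$. Every edge lighter than $f$ under $L_{i-1}$ is also lighter than $f$ under $L_{i-1}'$. Since $f\in F_i'$, these edges do not connect the endpoints of $f$. So $f\in F_i$, which proves the claim.

By the claim, every edge available to $F_i$ is available to $F_i'$, and so $|F_i'|\ge|F_i|$. Summing over the rounds gives
\[
\sum_{f\in E(G)}\big(L_i(f)-L_i'(f)\big)\le L_i'(e)\le U .
\]
The terms are nonnegative integers, so $L_i$ and $L_i'$ differ on at most $U$ edges of $G$.

Keep each $T_i$ by Theorem~\ref{thm:msf}, and process $i=1,\dots,k$ in order. In round $i$, we insert, delete or reweight $e$ and the edges whose load $L_{i-1}$ changed. This takes $O(U)$ updates, each causing at most one swap. The load $L_i$ can change only on these edges and on the swapped edges. The total time is $\tO(kU\tau)$, where $k=\tO(\mu^3)$ and $U=\tO(\mu^2)$.
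\end{proof}

\section{Minimum Cover Data Structure}\label{sec:cover}

Let $T$ be a tree on $V$, and let $Q$ be a multiset of at most $m$ pairs of distinct vertices, called \emph{chords}. A chord \emph{covers} a tree edge $g$ if its endpoints are on different sides of $g$, meaning in different components of $T-g$. Let $\cov(g)$ be the number of chords that cover $g$. This section and the next prove the following theorem.

\begin{theorem}\label{thm:cover}
Let $1\le h\le m+1$. There is a data structure that supports swaps in $T$ and insertions and deletions of chords in $\tO(h^2\tau)$ time each. After each update it either reports that $\cov(g)\ge h$ for all tree edges $g$, or returns an edge $g$ minimizing $\cov(g)$ together with the fewer than $h$ chords that cover it. It is deterministic apart from the minimum spanning forest algorithm, and its time bound is worst-case if $\tau$ is.
\end{theorem}

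The degree reduction in Appendix~\ref{app:degree} lets us assume the following. The tree has at most $M=5m$ nodes and maximum degree three, and it is rooted at a fixed leaf. Each node is an endpoint of at most one chord. Some tree edges are \emph{auxiliary} and are excluded from the minimum. An update adds and removes $O(1)$ nodes, tree edges and chords, and its result is again a tree. The update \emph{touches} the endpoints of all tree edges and chords that it adds or removes. A chord that is deleted and inserted again counts as a new chord.

\subsection{Clusters and Traces}

\begin{definition}
A \emph{cluster} is a node set $K$ that induces a subtree of $T$, together with two \emph{ports} $a_K,b_K\in K$, possibly equal, such that every tree edge leaving $K$ is incident to a port. The \emph{spine} of $K$ is the path from $a_K$ to $b_K$. The other edges of $T[K]$ are its \emph{off-spine} edges. For $u\in K$, let $\pi(u)$ be the spine node nearest to $u$, and let $\pos(u)$ be the distance from $a_K$ to $\pi(u)$.
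\end{definition}

The next lemma is a standard tree partition. We prove it in Appendix~\ref{app:partition}, since we need a running time that depends on the number of chords rather than on the size of $T$.

\begin{lemma}\label{lem:partition}
Given a nonempty set $B\subseteq Q$ and an integer $z\ge1$, the nodes of $T$ can be partitioned into at most $1+12|B|/z$ clusters, each containing at most $z$ endpoints of chords in $B$. In $\tO(|B|)$ time we can find the ports and label every node with its cluster.
\end{lemma}

Consider such a set $B$ and partition, and let updates occur afterwards. A cluster is \emph{live} until one of its nodes is touched. A chord of $B$ is \emph{live} while both of its endpoints are in live clusters. No tree edge incident to a live cluster has changed, so it is still a cluster of the current tree, with the same spine and positions. Also, every live chord is still in $Q$.

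\begin{definition}
A live chord $x=uv$ is \emph{internal} if $u$ and $v$ are in the same cluster, and \emph{external} otherwise. If $x$ is internal, $\tr(x)$ is the edge set of the tree path from $u$ to $v$. If $x$ is external, $\tr(x)$ consists of the edges on the paths from $u$ to $\pi(u)$ and from $v$ to $\pi(v)$.
\end{definition}

The trace lies inside the clusters of $u$ and $v$, so it does not change while $x$ is live.

\begin{lemma}\label{lem:trace}
A live chord $x$ covers every edge in $\tr(x)$. If it covers an edge $g\notin\tr(x)$, then $x$ is external and $g$ is not an off-spine edge of any live cluster.
\end{lemma}

\begin{proof}
An internal chord covers exactly its trace, so let $x=uv$ be external. The tree path from $u$ to $v$ leaves the cluster of $u$ through a port. It therefore begins with the path from $u$ to $\pi(u)$. The same holds at $v$, which proves the first statement.

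Suppose $x$ covers an off-spine edge $g$ of a live cluster $K$. The component of $T[K]-g$ that avoids the spine contains no port, so it is a whole side of $g$. It contains an endpoint of $x$, say $u$, but it does not contain $\pi(u)$. Hence $g\in\tr(x)$.
\end{proof}

\subsection{The Certificate}

Give the clusters distinct identifiers of $\beta=\lceil\log_2M\rceil$ bits. A \emph{pattern} is an ordered pair of conditions, possibly equal, each prescribing the value of one bit. There are $4\beta^2$ patterns. A cluster is \emph{red} under a pattern if its identifier meets both conditions, and a node is red if its cluster is.

Given a cluster $Z$ and one or two other clusters, some pattern makes $Z$ red and the others not red. Indeed, for each of the others we can choose a bit in which it differs from $Z$, and prescribe the value that $Z$ has there.

\begin{definition}\label{def:cert}
Each pattern defines two weighted multigraphs $H^+$ and $H^-$, called \emph{test graphs}. Their vertices are the clusters. Their edges are the live external chords with at most one red endpoint. A chord with no red endpoint has weight $0$ in both graphs. A chord with red endpoint $u$ has the positive weights
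\[
1+\pos(u)\ \text{ in }H^+,\qquad M-\pos(u)\ \text{ in }H^- .
\]
There are $q=8\beta^2$ test graphs. For each test graph $H$, put $H_1=H$ and $H_{j+1}=H_j\setminus\MSF(H_j)$. The \emph{certificate} $C$ is the union of the forests $\MSF(H_1),\dots,\MSF(H_h)$ over all test graphs $H$.
\end{definition}

\begin{lemma}\label{lem:cert}
Let $x\notin C$ be a live chord that covers a tree edge $g\notin\tr(x)$. Then at least $h$ chords of $C$ cover $g$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trace}, $x$ is external, and either $g$ is on the spine of a live cluster $Z$, or no live cluster contains both endpoints of $g$. In the second case, let $Z$ be the cluster of one endpoint of $x$. In both cases:
\begin{itemize}[itemsep=0pt]
\item every live cluster other than $Z$ lies entirely on one side of $g$;
\item there is a number $p$ such that two nodes of $Z$ are on the same side of $g$ whenever their positions are both at most $p$ or both greater than $p$.
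\end{itemize}
Choose a pattern under which $Z$ is red, but no other cluster containing an endpoint of $x$ is red. Since $x$ is external, it has at most one red endpoint, so it is an edge of both test graphs of this pattern. Let $H=H^-$ if $x$ has an endpoint in $Z$ of position greater than $p$, and let $H=H^+$ otherwise.

Fix $j\le h$. As $x\notin C$, it is an edge of $H_j$ outside $\MSF(H_j)$. So $x$ is the heaviest edge of a cycle $\Gamma$ whose other edges are in $\MSF(H_j)$. Each cluster on $\Gamma$ is live and contains exactly two endpoints of chords of $\Gamma$. We claim that these two endpoints are on the same side of $g$.

Only $Z$ needs an argument. If $Z$ is on $\Gamma$, then some chord of $\Gamma$ has positive weight, and hence so does $x$. Thus $x$ has a red endpoint $u$, which must lie in $Z$. Let $u'$ be the other endpoint in $Z$. It is the only red endpoint of its chord, and the weight of that chord is at most the weight of $x$. If $H=H^+$, this gives $\pos(u')\le\pos(u)\le p$. If $H=H^-$, it gives $\pos(u')\ge\pos(u)>p$. The claim follows.

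By the claim, each side of $g$ contains an even number of endpoints of chords of $\Gamma$. So an even number of these chords cover $g$. One of them is $x$, and therefore some chord of $\MSF(H_j)$ covers $g$. The $h$ forests of $H$ are disjoint, which proves the lemma.
\end{proof}

\subsection{The One-level and Multi-level Data Structures}

\head{One-level Definition}
A \emph{level} is built for a nonempty set $B$ of chords. It consists of the partition of Lemma~\ref{lem:partition} with
\[
z=24qh=\tO(h),
\]
and of dynamic minimum spanning forests for the $qh$ graphs $H_1,\dots,H_h$ of Definition~\ref{def:cert}. Each cluster has a list of the chords of $B$ with an endpoint in it, and each such endpoint $u$ stores $\pi(u)$ and $\pos(u)$. The level \emph{owns} the set $D$ of its live chords that are not in its certificate $C$.

\head{Multi-level Definition}
The full data structure is a stack of levels, numbered $1,\dots,\ell$ from the bottom. All levels refer to the same tree $T$, but their partitions are unrelated, and each uses its own label field. We write $B_i,C_i,D_i$ and $\tr_i$ for the objects of level $i$. We maintain two conditions.
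\begin{enumerate}[label=(I\arabic*),itemsep=0pt]
\item $D_i\cap B_j=\emptyset$ whenever $i<j$. In particular, each chord has at most one owner.
\item A top tree on $T$ stores the value $w(g)+h$ on each auxiliary edge $g$, and $w(g)$ on each other edge $g$, where
\[
w(g)=\sum_{i=1}^{\ell}\big|\{x\in D_i:g\in\tr_i(x)\}\big| .
\]
\end{enumerate}
Chords of $Q$ with no owner are \emph{free} and are kept in a list. The stack is \emph{settled} if no chord is free. The schedules in Section~\ref{sec:multi} ensure that $\ell=O(\log^2n)$ at all times, and the time bounds below assume this.

\begin{lemma}\label{lem:exact}
In a settled stack, $w(g)\le\cov(g)$ for every tree edge $g$. If $w(g)<h$, then every chord covering $g$ is counted in $w(g)$, so $w(g)=\cov(g)$.
\end{lemma}

\begin{proof}
The inequality follows from (I1) and Lemma~\ref{lem:trace}. Suppose some chord covering $g$ is not counted. Among all such chords, choose $x$ whose owner $i$ is highest. Lemma~\ref{lem:cert} gives $h$ chords of $C_i$ that cover $g$. They are live at level $i$, so they are in $Q$ and have owners. Level $i$ does not own them, and by (I1) no lower level does. They are therefore owned by higher levels. By the choice of $x$ they are all counted, and so $w(g)\ge h$.
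\end{proof}

\begin{lemma}\label{lem:query}
The output required by Theorem~\ref{thm:cover} can be read from a settled stack in $\tO(h)$ time.
\end{lemma}

\begin{proof}
Find an edge $g$ of least stored value. If this value is at least $h$, then every non-auxiliary edge is covered at least $h$ times. Otherwise $g$ is not auxiliary, and Lemma~\ref{lem:exact} gives $\cov(g)=w(g)\le w(g')\le\cov(g')$ for all non-auxiliary $g'$.

In the latter case, each chord covering $g$ has $g$ in its trace at its owning level. It therefore has an endpoint in the cluster of that level which contains $g$. On each level we look up this cluster, if there is one, and test its at most $z$ owned chords by distance queries.
\end{proof}

\section{Initialization and Update Algorithms}\label{sec:algorithms}

We first treat a single level and then the stack. Section~\ref{sec:final} combines the result with the tree packing.

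\subsection{One-level Algorithms}

\begin{lemma}\label{lem:one-init}
A level for $B$ can be built in $\tO(h|B|\tau)$ time. When built, it owns at least $|B|/2$ chords.
\end{lemma}

\begin{proof}
Compute the partition. For an endpoint $u$ in cluster $K$, the node $\pi(u)$ is the median of $u,a_K,b_K$, and $\pos(u)$ is given by a distance query. For each test graph, build $H_1,\dots,H_h$ in order by inserting their edges. This takes at most $qh|B|$ insertions in total.

At this moment every chord of $B$ is live. Each forest has fewer edges than there are clusters, so $|C|\le qh\cdot12|B|/z=|B|/2$.
\end{proof}

\begin{lemma}\label{lem:one-update}
When a node is touched, a level can be updated in $\tO(h^2\tau)$ time. Its owned set $D$ gains no chords and loses $\tO(h)$ chords, which are listed within the same time.
\end{lemma}

\begin{proof}
Read the label of the node. If it is not in a live cluster, nothing changes. Otherwise one cluster and at most $z$ chords cease to be live. We remove these chords one at a time from each test graph $H$ that contains them.

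Suppose $H_j$ loses an edge $x$. If $x\notin\MSF(H_j)$, the forest is unchanged and $H_{j+1}$ loses $x$. If $x$ is in the forest and is replaced by $y$, then $H_{j+1}$ loses $y$. If $x$ is in the forest and has no replacement, $H_{j+1}$ is unchanged. So one deletion from $H$ causes at most one deletion, and no insertion, in each of $H_1,\dots,H_{h+1}$.

A live chord is in $D$ exactly when it belongs to $H_{h+1}$ for every test graph $H$ that contains it. Thus $D$ only shrinks. It loses at most $z$ chords that cease to be live, and at most $zq$ further chords that leave some $H_{h+1}$. The work is dominated by at most $zqh=\tO(h^2)$ deletions.
\end{proof}

\subsection{Multi-level Algorithms}\label{sec:multi}

We change the stack only through the following operations.

\begin{description}[font=\normalfont]
\item[\Apply] takes one update. It first runs Lemma~\ref{lem:one-update} on every level, for every existing node that the update touches. Each chord that loses its owner becomes free, and its trace is subtracted from $w$. Only then are $T$ and $Q$ changed. New chords are free, new tree edges have $w=0$, and new nodes belong to no cluster.
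\item[\Settle] repeats the following while some chord is free. It builds a level for the set of all free chords, pushes it on the stack, and adds to $w$ the traces of the chords that this level owns.
\item[\Pop] subtracts from $w$ the traces of the chords owned by the top level, makes them free, and discards the level.
\end{description}

\begin{lemma}\label{lem:ops}
The three operations preserve (I1) and (I2), and they have the following costs.
\begin{enumerate}[itemsep=0pt]
\item \Apply{} takes $\tO(h^2\tau)$ time and creates $\tO(h)$ free chords.
\item With $f$ free chords, \Settle{} takes $\tO(1+fh\tau)$ time and pushes at most $1+\log_2m$ levels.
\item \Pop{} takes $\tO(h|B|\tau)$ time on a level built for $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
A level is built only from free chords, and owned sets never grow. This gives (I1). A trace consists of at most two paths, so it can be added or subtracted in $\tO(1)$ time. When \Apply{} changes $T$ and $Q$, no live cluster contains a touched node. Hence any deleted chord is free, the traces of owned chords are unaffected, and no added or removed tree edge lies in such a trace. This gives (I2).

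The costs follow from Lemmas~\ref{lem:one-init} and~\ref{lem:one-update}. For \Settle, note that each new level at least halves the number of free chords.
\end{proof}

It follows that, starting from a settled stack, we can apply any $b\ge1$ updates and settle again in $\tO(bh^2\tau)$ time. Doing so adds $O(\log n)$ levels. It remains to arrange that the current stack is always the result of $O(\log n)$ such batches.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Initialize by making all chords free and calling \Settle. Choose $J=O(\log n)$ such that $2^J$ is at least $m$ and at least the number of memory words that the stack can occupy. Step $t$ is the processing of the $t$-th update. By Lemma~\ref{lem:query}, it suffices to have a settled stack for the current $T$ and $Q$ at the end of each step.

\head{Amortized Schedule}
In step $t$, first call \Apply. If $2^J$ divides $t$, pop all levels. Otherwise, let $2^j$ be the largest power of two dividing $t$, and pop the levels pushed after step $t-2^j$. Finally call \Settle.

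After step $t$, the levels come from at most $J+1$ calls of \Settle: one at the last multiple of $2^J$, and one for each nonzero bit of $t\bmod2^J$. So there are $O(\log^2n)$ levels.

A call of \Settle{} at a multiple of $2^J$ costs $\tO(mh\tau)$, which is $\tO(h\tau)$ per update. In any other step, the levels that survive the pops are exactly those present at the end of step $t-2^j$, when no chord was free. So every free chord was inserted, or given up by one of these levels, during the last $2^j$ calls of \Apply. There are $\tO(2^jh)$ such chords, and \Settle{} costs $\tO(2^jh^2\tau)$. For each $j$, this happens at most once in $2^j$ steps. Each \Pop{} is charged to the construction of its level. The amortized time is $\tO(h^2\tau)$.

\head{Worst-case Schedule}
Now let $\tau$ be a worst-case bound, so that all bounds in Lemma~\ref{lem:ops} are worst-case. We make the entire data structure persistent by path copying~\cite{DSST89}. Specifically, its memory, including the dynamic trees and the spanning forests, is stored at the leaves of a binary trie of depth $O(\log n)$. A write copies one root-to-leaf path. A version is then a pointer to a root, and we can resume computation from any version at a slowdown of $O(\log n)$, without affecting other versions.

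For $0\le j\le J$ and each multiple $t$ of $2^j$, we define a settled version $\calS_{j,t}$ that reflects the first $t$ updates. Every $\calS_{j,0}$ is the initial stack. For $t>0$:
\begin{itemize}[itemsep=0pt]
\item $\calS_{J,t}$ is obtained from $\calS_{J,t-2^J}$ by applying the next $2^J$ updates, popping all levels, and settling.
\item For $j<J$, let $t'=\max\{0,\,2^{j+1}(\lfloor t/2^{j+1}\rfloor-1)\}$. Then $\calS_{j,t}$ is obtained from $\calS_{j+1,t'}$ by applying updates $t'+1,\dots,t$ and settling. Here $t-t'\le3\cdot2^j$.
\end{itemize}
The levels of $\calS_{j,t}$ come from at most $J-j+1$ calls of \Settle, so there are $O(\log^2n)$ of them. By Lemma~\ref{lem:ops}, computing $\calS_{j,t}$ from its predecessor takes $\tO(2^jh^2\tau)$ time. We spread this work evenly over steps $t,\dots,t+2^j-1$.

The predecessor is ready when it is needed. Unless it is the initial stack, $\calS_{j+1,t'}$ is finished by step $t'+2^{j+1}-1<t$, and $\calS_{J,t-2^J}$ is finished by step $t-1$. At most one computation is running for each $j$, so a step takes $\tO(h^2\tau)$ time. The version $\calS_{0,t}$ is finished within step $t$, and we read the output from it.

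To keep the space polynomial, we end the computation of $\calS_{J,t}$ by copying its trie into fresh nodes, in $\tO(2^J)$ time. Every version still needed in step $t$ then uses only trie nodes created in the last $O(2^J)$ steps. So the storage can be reused cyclically.
\end{proof}

\subsection{Finding the Global Minimum Cut and Proof of Theorem~\ref{thm:main}}\label{sec:final}

We maintain a spanning forest of $G$ to test connectivity. For each power of two $\mu\le c$, we maintain the $\mu$-packing and two kinds of structures. Each structure may \emph{offer} a cut together with a value.

\begin{enumerate}
\item For each tree $T_i$ of the packing, we run Theorem~\ref{thm:cover} with $Q=E(G)$ and $h=c+1$. If it returns an edge $g$, it offers the cut defined by $T_i-g$, with value $\cov(g)$.
\item For each integer $s$ with $\mu\le s<2\mu$, we proceed as in~\cite{dVC25}. We maintain a spanning forest of the $s$-light edges by Theorem~\ref{thm:msf} and store it in Euler tour trees. Each vertex has a list of its $s$-heavy edges, and its weight is the length of this list. The components are kept in a search tree ordered by total weight. If there are at least two components, the structure offers the cut around one of least weight, with that weight as its value.
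\end{enumerate}

If $G$ is disconnected, we output $\lambda=0$ and the empty edge set. Otherwise we take an offer of least value, and output its cut if the value is at most $c$. If there is no such offer, we report that $\lambda>c$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove correctness. The value of an offer of the first kind equals the size of its cut. The value of an offer of the second kind is at least the size of its cut, because every edge leaving a component is $s$-heavy. So all values are at least $\lambda$, and any offer of value $\lambda$ is a minimum cut. In particular, the answer is correct when $\lambda>c$.

Suppose $1\le\lambda\le c$. Take the power of two $\mu$ with $\mu\le\lambda<2\mu$, and a set $X$ as in Lemma~\ref{lem:dichotomy}. By Lemma~\ref{lem:load}, $T_i=F_i$ for all $i$. If some $T_i$ has just one edge $g$ in $\partial X$, then the sides of $g$ are $X$ and $V\setminus X$. Thus $\cov(g)=\lambda$, and the structure for $T_i$ offers value $\lambda$. Otherwise the second alternative of the lemma holds. Then $X$ is a component of the $\lambda$-light edges and has weight exactly $\lambda$, so the structure for $s=\lambda$ offers value $\lambda$.

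For an offer of the first kind, Theorem~\ref{thm:cover} lists the cut edges. If an offer of the second kind has value $\lambda$, then the $s$-heavy edges incident to its component are exactly the cut edges. The Euler tour tree lists them in $\tO(c)$ time.

Next we bound the update time for one value of $\mu$. By Lemma~\ref{lem:recourse}, the packing costs $\tO(\mu^5\tau)$. Each of the $\mu$ structures of the second kind sees $\tO(\mu^2)$ edge changes, for a total of $\tO(\mu^3\tau)$. Each structure of the first kind receives one chord update and $\tO(\mu^2)$ swaps, at a cost of $\tO(\mu^2c^2\tau)$, and there are $\tO(\mu^3)$ of them. Summing over $\mu$ gives $\tO(c^7\tau)$. Parts (a) and (b) now follow from Theorem~\ref{thm:msf}(i) and (ii).

For part (c), use Theorem~\ref{thm:msf}(iii). Minimum spanning forests are unique. So until a failure occurs, our outputs and the operations we send to the spanning forest algorithm are determined by the updates of $G$, and adaptivity does not help the adversary. Each persistent version of that algorithm is the result of an ordinary sequence of operations. A union bound over the polynomially many operations completes the argument.

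For part (d), we still maintain every packing in full. At initialization, for each $\mu$ we sample $\lceil10a\mu\ln n\rceil$ indices from $\{1,\dots,k\}$ independently and uniformly, where $a$ is a large constant. We keep structures of the first kind only for these indices. Against an oblivious adversary, the packing is independent of the sample. So when the first alternative of Lemma~\ref{lem:dichotomy} holds, we miss all of its indices with probability at most $(1-\frac1{10\mu})^{10a\mu\ln n}\le n^{-a}$. The second alternative is handled as before. The structures of the first kind now cost $\tO(\mu^3c^2\tau)$ in total, so the update time is $\tO(c^5\tau)=\tO(c^5)$.
\end{proof}

To initialize the algorithm, we start with no edges and insert the edges of $G$ one at a time. Apart from setting up edgeless instances of Theorem~\ref{thm:msf}, this costs $O(m)$ times the update bound.

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
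Kenneth-Mordoch and Krauthgamer~\cite[Section 2.1]{KK26} prove the following. Given a threshold $d$, one can process updates of a simple graph in $\tO(n/d)$ worst-case time each, and report $\lambda$ within the same time whenever the minimum degree is at least $d$. Their algorithm succeeds with high probability against an oblivious adversary.

Run it alongside Theorem~\ref{thm:main}(d), with $c=d=\lceil n^{1/6}\rceil$. When our algorithm reports $\lambda>c$, the minimum degree exceeds $d$, and we use their answer. Both algorithms take $\tO(n^{5/6})$ time per update.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
By Karger's sampling theorem~\cite{Kar99}, there is an integer $R=O(\varepsilon^{-2}\log n)$ with the following property. If each edge is kept independently with probability $p\ge R/\lambda$, then with high probability every cut has $(1\pm\varepsilon)p$ times its original size.

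For $0\le j\le\lceil\log_2m\rceil$, let $G_j$ keep each inserted edge with probability $2^{-j}$, and run Theorem~\ref{thm:main}(d) on $G_j$ with $c=4R$. Output $2^j\lambda(G_j)$ for the least $j$ with $\lambda(G_j)\le c$. If $\lambda\le c$, the output is exact. Otherwise let $j^*$ be the largest index with $2^{-j^*}\lambda\ge R$. The sampling theorem applies to all $j\le j^*$, and it gives $\lambda(G_{j^*})\le(1+\varepsilon)2R\le c$. So the chosen index is at most $j^*$, and the output is $(1\pm\varepsilon)\lambda$.
\end{proof}

\appendix

\section{Reduction to Trees of Maximum Degree Three}\label{app:degree}

We justify the assumptions made after Theorem~\ref{thm:cover}. Replace each vertex $v$ by a path of auxiliary edges. The path starts with a permanent head node. It then has one node for each tree edge at $v$ and one for each chord at $v$, in any order. Each original tree edge or chord $uv$ now joins its own node on the path of $u$ to its own node on the path of $v$.

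The result is a tree of maximum degree three with at most $n+2(n-1)+2m\le5m$ nodes. Each node is an endpoint of at most one chord. Head nodes are leaves, and we fix one of them as the root. Removing an original tree edge splits none of the auxiliary paths, so the same chords cover it as before.

To add an original tree edge or a chord, append one node to each of two paths. To remove one, splice its two nodes out of their paths. So each swap or chord update becomes one update that changes $O(1)$ nodes, tree edges and chords.

\section{Partitioning a Tree into Clusters}\label{app:partition}

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
Let $W$ be the set of the $2|B|$ endpoints, and let $W'$ be its closure under lowest common ancestors. Such a closure at most doubles the size of a set. It is found by sorting the set in preorder and adding the lowest common ancestors of consecutive nodes. One more scan in preorder gives the tree on $W'$ in which each node points to its nearest proper ancestor in $W'$.

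Process this tree from the bottom up. The \emph{count} of a node is the sum of the counts of its unselected children, plus one if the node is in $W$. Select the node if its count exceeds $z$. Each node of $W$ contributes to the count of at most one selected node, so at most $2|B|/z$ nodes are selected. Let $S$ be the closure of the selected set under lowest common ancestors. Then $|S|\le4|B|/z$.

The clusters are the single nodes of $S$ and the components of $T-S$. The top node of a cluster is the root, a node of $S$, or a child of a node of $S$. Every node has at most two children, so there are at most $1+3|S|\le1+12|B|/z$ clusters.

A single node is a cluster with equal ports and contains at most one endpoint. Now let $K$ be a component of $T-S$. If $K$ meets $W$, the lowest common ancestor of $K\cap W$ is an unselected node of $K\cap W'$. Its count includes all of $K\cap W$, so $|K\cap W|\le z$.

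At most one edge leaves $K$ upwards, and it does so from the top node, which we take as $a_K$. At most one edge leaves $K$ downwards: two such edges would lead to two nodes of $S$ whose lowest common ancestor is in $K$, although $S$ is closed. Let $b_K$ be the endpoint in $K$ of the downward edge if there is one, and let $b_K=a_K$ otherwise.

To label the nodes, go through the top nodes of the clusters in preorder, and assign each cluster's label to the entire subtree of its top node. Every node ends up with the label of its nearest ancestor that is a top node, which is the label of its own cluster. The ports $b_K$ are then found by reading the labels of the parents of the nodes in $S$. The whole procedure uses $\tO(|B|)$ dynamic tree operations.
\end{proof}

\end{document}
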